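# Confined random knots have quadratic crossing number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Join $n$ independent uniform points of a cube in cyclic order. We prove that, except with probability exponentially small in $n$, the resulting knot has crossing number of order $n^2$ and bridge number of order $n$. In particular, the Frisch–Wasserman–Delbrück conjecture holds for uniform random polygons. The same conclusions hold for random grid diagrams and random petal diagrams. The petal case proves the conjectured exponential decay of knot probabilities in the Petaluma model.

## 1. Introduction

### The models

Given points $A_0,A_1,\dots$ in the plane and heights $z_1,z_2,\dots$, form a *chord path* by placing the segment $A_{i-1}A_i$ at height $z_i$ and joining consecutive segments vertically. We consider three random knots $K_n$, with indices modulo $n$.

* **Polygon model.** Join $n$ independent points cyclically by straight segments. Their common density is continuous and positive on an open convex set $\Omega\subset\mathbb R^3$ and zero elsewhere. This includes Millett's uniform random polygon [Mi] and the Gaussian projection model of Kolpakov and Rivin [KR].
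* **Grid model.** Take the closed chord path with independent uniform points $A_i$ on the unit circle and independent uniform heights in an interval. This is the knot of a random grid diagram [E].
* **Petal (Petaluma) model.** Here $n$ is odd, $A_i$ is the point of the unit circle at angle $i\pi(n+1)/n$, and the heights are independent and uniform. This is the petal diagram of Adams et al. [A+] with a uniformly random permutation [EHLN1].

### Previous results

The Frisch–Wasserman–Delbrück conjecture says that a long random closed curve is knotted with probability tending to one. For lattice polygons and unconfined equilateral polygons it was proved by finding small connected summands [SW, P, D]. Such summands are believed to be rare in the models above, where each edge is comparable in length to the whole knot. The best results I know are the following.

* For petals, Even-Zohar, Hass, Linial and Nowik [EHLN2] proved $\Pr(K_n=K)=O(n^{-1/10})$, uniformly in $K$. Exponential decay for each fixed $K$ is conjectured in [E, §3.5].
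* For grids, Witte [W] proved that the knotting probability tends to one.
* For uniform random polygons, even this statement is posed as open in [EHLN2].
* The Casson invariant of a random petal knot has order $n^2$ [EHLN1]. This gives only a linear lower bound on crossing number, with probability bounded away from zero. Cohen and Ville [CV, §2.1] record the distribution of the crossing number as an open question.

### New results

The *trunk* of a knot [O] is the minimum, over its Morse embeddings, of the largest number of intersections with a regular horizontal plane.

**Theorem 1.** In each of the three models there is $\kappa>0$ such that, for all large $n$, with probability at least $1-e^{-\kappa n}$,
$$\operatorname{trunk}(K_n)\ge\kappa n,\qquad \operatorname{bridge}(K_n)\ge\kappa n,\qquad \operatorname{cr}(K_n)\ge\kappa n^2 .$$
In particular, $\Pr(K_n=K)\le e^{-\kappa n}$ for every fixed knot $K$ and all large $n$.

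All three orders are optimal, since always $\operatorname{trunk}\le2\operatorname{bridge}\le n$ and $\operatorname{cr}\le n^2/2$. We make no attempt to optimize $\kappa$.

### Method

The idea of [A+] is that a knot can be drawn as straight passes through one place, with all its topology stored in the order of their heights. Removing the lowest pass of their trefoil $(1,3,5,2,4)$ leaves an arc with height order $(2,4,1,3)$, which we call a *lasso*. A lasso acts like a closed ring: an arc threaded through it cannot be freed, whatever other arcs are present. This replaces the small connected summand.

We cut $K_n$ by a horizontal plane and use lassos to show that compressing the plane changes little of the knot (§6). The resulting incompressible sphere forces large trunk (§3). The topological background is the theory of essential tangles [L]. Balanced level curves are used as in [BO], and planar separators as in [MPSS].

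All surfaces and arcs are tame and in general position. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $e^{-cn}$, for some $c>0$ and all large $n$.

## 2. Hooked arcs and lassos

Let $b$ be a properly embedded arc in a ball $B$, and let $a$ be a path in $B-b$ with ends on $\partial B$. Put $\chi_b(a)=0$ if $a$ is homotopic in $B-b$, relative to its ends, into $\partial B-b$. Otherwise put $\chi_b(a)=1$. This number is unchanged by reversing $a$, and by homotopies in which its ends slide on $\partial B-b$.

Two disjoint proper arcs $a,b$ are *hooked* if $\chi_b(a)=1$ or $\chi_a(b)=1$. The *hooking graph* of a family of arcs joins the hooked pairs. We use two immediate facts.

**(F1)** If a proper disk disjoint from $a\cup b$ separates $a$ from $b$, then $\chi_b(a)=0$. Hence a family with connected hooking graph lies on one side of any proper disk that misses it.

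**(F2)** If $\beta$ is a path in $\partial B-b$ and $\chi_b(a_1\beta a_2)=0$, then $\chi_b(a_1)=\chi_b(a_2)$.

Let $S=\{z=0\}\cup\{\infty\}$, bounding the balls $B_+$ and $B_-$. A *chord arc* is a chord path on one side of $S$ whose ends are joined vertically to $S$.

A *lasso* is a chord arc on five points in convex position with cyclic order $A_0,A_2,A_4,A_1,A_3$, and with heights $0<h_3<h_1<h_4<h_2$. Its *frame* and *base* are
$$Q=A_1A_2\times[0,h_2],\qquad Z=\operatorname{conv}(A_0,\dots,A_4)\times[0,h_4].$$

**Lemma 2.** Let $b$ be a lasso, and let $a$ be a path in $B_+-(Z\cup\partial Q)$ with ends on $S$. If the algebraic intersection number $a\cdot Q$ is zero, then $\chi_b(a)=0$. If it is odd, then $\chi_b(a)=1$.

*Proof.* The set $Z\cup\partial Q$ contains $b$, and is a prism standing on $S$ with one unknotted arch attached. Its complement in $B_+$ meets $S$ in an open disk and has fundamental group $\mathbb Z$, generated by the meridian $\mu$ of the top chord. So $a$ is homotopic, with sliding ends, to $\mu^{\pm a\cdot Q}$. This proves the first claim.

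Seen from above, $b$ has three crossings. Naming each by its two chords, we meet them in the order

> over 13, under 14, over 24, under 13, over 14, under 24.

Colour the four successive arcs of the diagram $0,1,2,0$. This is a Fox 3-colouring, so it defines a homomorphism $\pi_1(B_+-b,\infty)\to S_3$. The group $\pi_1(S-b,\infty)$ is generated by the meridian of the first arc, which has colour $0$. The top chord has colour $1$. Thus no odd power of $\mu$ lies in the image of $\pi_1(S-b,\infty)$. ∎

## 3. A criterion for large trunk

This section is deterministic. Let $\Sigma$ be a sphere transverse to a knot $K$. It cuts $K$ into *strands*, which lie alternately in the two balls it bounds. An *interval* is a sequence of consecutive strands. Call $\Sigma$ *incompressible* if the boundary of every proper disk in either ball that misses $K$ also bounds a disk in $\Sigma-K$.

Fix $m$ disjoint intervals of at least three strands each, called *blocks*. The first and last strands of a block are its *end strands*, and the others are its *core strands*. The endpoints of its core strands are its *marked points*.

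For a set $V$ of blocks and one of the two balls $B$, let $C_B(V)$ consist of the core strands in $B$ of the blocks outside $V$. An end strand $a\subset B$ is *$V$-parallel* if it is homotopic in $B-C_B(V)$, with sliding ends, to some other strand, with either orientation. This property persists when $V$ is enlarged.

**Proposition 3.** Let $\Sigma$ be incompressible, $s>0$ and $m>3s+1$. Suppose that whenever $|V|\le s$:

* **(H1)** for each ball $B$, the family $C_B(V)$ is nonempty and has connected hooking graph, and every other block strand in $B$ is hooked to one of its members;
* **(H2)** at most $s/5$ end strands are $V$-parallel.

Then $\operatorname{trunk}(K)>s/20$.

*Proof.* Suppose that $\operatorname{trunk}(K)\le s/20$.

**Step 1: a balanced curve.** Isotope $K$ to realize its trunk, carrying $\Sigma$ along, and choose one marked point in each block. We may assume that $\Sigma\subset\mathbb R^3$, that height is Morse on $\Sigma$, and that the critical points and chosen points have distinct heights.

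The Reeb graph of the height on $\Sigma$ is a tree of maximum degree three, carrying the $m$ chosen points. At a centroid, every branch carries at most $m/2$ of them, and some branch carries at least $(m-1)/3$. So some generic level curve $\gamma_0\subset\Sigma$ has more than $s$ chosen points on each side. It bounds a horizontal disk that meets $K$ at most $s/20$ times.

Among embedded disks $D$ transverse to $K$ and $\Sigma$, with $\partial D=\gamma_0$ and $|D\cap K|\le s/20$, choose one for which $D\cap\Sigma$ has the fewest curves. For each such curve $\gamma$, including $\gamma_0$, let $D_\gamma\subset D$ be the subdisk it bounds, and put $p(\gamma)=|D_\gamma\cap K|$.

Then $p(\gamma)\ge1$. Otherwise, by incompressibility, an innermost curve in $D_\gamma$ bounds a disk in $\Sigma-K$. In that disk take an innermost curve $\gamma'$ of $D\cap\Sigma$, which cannot be $\gamma_0$. Replacing $D_{\gamma'}$ by the disk of $\Sigma-K$ bounded by $\gamma'$, and pushing off, contradicts minimality.

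**Step 2: the inductive claim.** For each curve $\gamma$ we construct a disk $E_\gamma\subset\Sigma$ bounded by $\gamma$, and sets of blocks $F_\gamma\subset V_\gamma$, such that:

1. every marked point in $E_\gamma$ belongs to a block of $V_\gamma$;
2. every block in $V_\gamma-F_\gamma$ has a $V_\gamma$-parallel end strand;
3. $|F_\gamma|\le3p(\gamma)-2$;
4. $|V_\gamma|\le2s/5$.

For $\gamma_0$, properties 1 and 4 contradict Step 1, and this will finish the proof.

Call $V$ *justified* if all but at most $s/5$ of its blocks have a $V$-parallel end strand. By (H2),
$$V\text{ justified and }|V|\le s\quad\Longrightarrow\quad |V|\le 2s/5.\tag{1}$$

We work outwards in $D$. Let $P$ be the piece of $D_\gamma$, cut along $\Sigma$, that is adjacent to $\gamma$. It is a connected planar surface in one of the balls, $B$, with boundary curves $\gamma,\gamma_1,\dots,\gamma_k$. Put $u=|P\cap K|$, so that $p(\gamma)=u+\sum p(\gamma_i)$.

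Form the union of the $V_{\gamma_i}$ one set at a time. Each partial union is justified, by properties 2 and 3. It has size at most $4s/5$, and hence at most $2s/5$ by (1). Add the blocks that meet $P$, and call the result $V'$. Then $|V'|\le2s/5+s/20$. Put $C=C_B(V')$. It misses $P$ and every $E_{\gamma_i}$.

**Step 3: the disk $E_\gamma$.** The surface $P$ and the disks $E_{\gamma_i}$ give a null-homotopy of $\gamma$ in $B-C$. By Dehn's lemma, $\gamma$ bounds a proper embedded disk in $B-C$. By (H1) and (F1), all of $C$ lies on one side of it. Define $E_\gamma$ to be the disk of $\Sigma$ bounded by $\gamma$ that misses $C$. The same argument applied to $C\cup a$ shows:

> $(*)$ A block strand $a\subset B$ that misses $P$ and every $E_{\gamma_i}$ also misses $E_\gamma$.

**Step 4: the region cut off by $P$.** The $k+1$ disks $E_\gamma,E_{\gamma_i}$ all miss the endpoints of $C$, so any two are nested or disjoint. The surface $P$ separates $B$. Let $W$ be the side for which $W\cap\Sigma$ is the closure of the set of points lying in an odd number of these disks. Then $W$ misses $C$, and $W\cap\Sigma$ has at most $k+1$ components.

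Every loop in $W$ is null-homotopic in $B-C$. To see this, push the interiors of the $k+1$ disks into a collar of $\Sigma$ in the other ball, pushing larger disks further. Together with $P$ they form an embedded sphere. It bounds a ball consisting of $W$ and a subset of the collar over the disks. Collapsing the collar maps this ball into $B-C$ and fixes $W$, which proves the assertion.

It follows that two strands in $W$ joining the same two components of $W\cap\Sigma$ are homotopic in $B-C$ with sliding ends.

Call a block *new* if it is outside $V'$ and has a marked point in $E_\gamma$. Choose such a point. It lies in no $E_{\gamma_i}$, so it lies in the component $R=E_\gamma-\bigcup\operatorname{int}E_{\gamma_i}$ of $W\cap\Sigma$. The strand of $B$ at this point is not in $C$, so it is an end strand of the block. It misses $P$, so it lies in $W$. By $(*)$, its other endpoint is not in $R$.

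There are at most $k$ other components of $W\cap\Sigma$. Hence the chosen end strand is $V'$-parallel for all but at most $k$ new blocks. Call the remaining new blocks *exceptional*.

**Step 5: counting.** First suppose that $(k,u)\ne(1,0)$, or that no block is exceptional. Let $V_\gamma$ consist of $V'$ and the new blocks. Let $F_\gamma$ consist of the $F_{\gamma_i}$, the blocks meeting $P$, and the exceptional blocks. Properties 1 and 2 hold, and
$$|F_\gamma|\le 3(p(\gamma)-u)-2k+u+k=3p(\gamma)-2u-k .$$
Since $(k,u)\ne(0,0)$, this gives property 3 when $(k,u)\neq(1,0)$. When $(k,u)=(1,0)$ we have $F_\gamma=F_{\gamma_1}$, so property 3 holds again. Finally, $V_\gamma$ is justified, and $|V_\gamma|\le|V'|+s/5+k\le s$ because $k\le s/20$. Property 4 follows from (1).

Now suppose that $(k,u)=(1,0)$ and that some block is exceptional, with chosen end strand $a$. Then $W\cap\Sigma$ has two components, so it is the disjoint union of $E_\gamma$ and $E_{\gamma_1}$. Every strand of $B$ with an endpoint in $E_\gamma$ lies in $W$. Since $a$ is not $V'$-parallel, it is the only strand of $B$ joining the two disks. By $(*)$, no block strand of $B$ has both endpoints in $E_\gamma$.

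Every marked point is an endpoint of a block strand of $B$, so $E_\gamma$ contains exactly one marked point. Let $V_\gamma=F_\gamma$ consist of the block of $a$ alone. All four properties hold, property 4 by (1) because $s\ge20p(\gamma)\ge20$. ∎

## 4. Patterns in the random knot

Put $d=500$ and $M=3d+3$. In the grid and petal models take the heights uniform in $[-M,M]$. In the polygon model, translate and rescale so that $\Omega$ contains the cylinder $x^2+y^2\le1$, $|z|\le M$.

Each model is given by a cyclic word of $n$ independent, identically distributed *letters*: the vertices, the pairs $(A_i,z_i)$, or the heights $z_i$. The strands cut out by $S$ correspond to the maximal runs of letters on one side of $S$.

A *pattern* is a set of words of a fixed length, of positive probability, with all letters on one side. A strand belongs to a pattern if its run does. Two patterns are *adjacent* if any two distinct strands, one from each, are hooked. Hooking is always considered between strands on the same side.

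**Proposition 4.** On each side of $S$ there are three disjoint patterns, whose strands are called *gates*, *rulers* and *bars*, with the following properties.

**(a)** A gate has parameters $x_j\in J_j=[3j,3j+1]$ for $1\le j\le d$. A ruler has a parameter $t\in[2,3d+2]$. Each parameter affects only its own strand. Let $\mathcal F$ record which strands are gates and rulers, and all data other than these parameters. Given $\mathcal F$, the parameters are independent, with densities between $1/\Lambda$ and $\Lambda$ on their intervals, for a constant $\Lambda$.

**(b)** For a gate $a$ and a ruler $b$, there are $\mathcal F$-measurable numbers $\xi_j=\xi_j(a,b)\in[-\frac12,\frac12]$ such that
$$\chi_b(a)\equiv\#\{j:x_j<t+\xi_j\}\pmod 2 .$$

**(c)** Every bar is hooked to every ruler.

**(d)** For every $\eta>0$ there is, on each side, a finite family $\mathcal T$ of patterns that is connected under adjacency. It includes the ruler and bar patterns, and its other members contain no gates or rulers. There is also a class of *caught* strands, of bounded run length, such that:

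* whether a strand is caught depends only on that strand;
* for each caught strand $a$, some pattern in $\mathcal T$ has all its strands other than $a$ hooked to $a$;
* an uncaught strand begins at any given letter with probability at most $\eta$.

*Proof.* We treat the upper side; the lower side is constructed in the same way. Consider three chord arcs with their points on the unit circle:

* the lasso $b(t)$ with heights $(2/5,\,t,\,1/5,\,3/5)$;
* an arc $a(x)$ of $d$ chords at heights $x_1,\dots,x_d$;
* an arc $a_0$ of one chord at height $1$.

Suppose the last two avoid the five points of the lasso, and all their chords cross its top chord in projection. Successive chords of $a(x)$ cross it in opposite directions, so Lemma 2 gives
$$\chi_{b(t)}(a_0)=1,\qquad \chi_{b(t)}(a(x))\equiv\#\{j:x_j<t\}\pmod 2. \tag{2}$$

**Petal model.** Any five consecutive points $A_i$ have the cyclic order required of a lasso, and any two chords with no common endpoint cross. Define rulers, gates and bars by the heights above, allowing each fixed height to vary by $1/100$. Then (a)–(c) hold with $\xi_j=0$.

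For (d), call a strand caught if it has at most $\ell$ chords and its heights differ from each other, from $0$ and from $M$ by at least $4\varepsilon$. The probability bound holds for large $\ell$ and then small $\varepsilon<1/10$. For integers $2\le i\le M/\varepsilon-1$, let $N_i$ be the pattern of lassos with $h_4<\varepsilon$ and $h_2\in(i\varepsilon,(i+1)\varepsilon)$.

A caught strand has exactly one chord below the tops of the lassos in a suitable $N_i$, so it is hooked to all of them. Likewise the bar pattern is adjacent to some $N_i$. The pattern of single chords at a height in $(\varepsilon,2\varepsilon)$ is adjacent to every $N_i$. These patterns and the ruler pattern form $\mathcal T$.

**Polygon and grid models.** A *model arc* is, respectively, a proper polygonal arc in $\Omega\cap B_+$, or a chord arc with distinct points on the unit circle and distinct heights in $(0,M)$. Almost surely every upper strand is a model arc.

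For a model arc $a$, let $[a]_\varepsilon$ be the pattern of words with positive heights that are within $\varepsilon$ of the following word. For polygons, it is the list of vertices of $a$, including both endpoints. For grids, it is $(A_0,0),(A_1,h_1),(A_2,h_2),\dots$.

We need a stability property. *If $a,b$ are disjoint model arcs and $\varepsilon$ is small, then $\chi_{b'}(a')=\chi_b(a)$ for all disjoint strands $a'\in[a]_\varepsilon$ and $b'\in[b]_\varepsilon$. This also holds with $a'=a$, and $\varepsilon$ can be chosen uniformly on compact sets of disjoint pairs.*

Indeed, choose $h>0$ below all interior vertices of $a$ and $b$. Whatever the neighbouring letters are, $a'\cup b'$ meets the slab $0\le z\le h$ in a braid, after slightly tilting any horizontal chord. Removing the slab therefore preserves the homeomorphism type of $(B_+,a',b')$. What remains is a small perturbation of the corresponding part of $a\cup b$.

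Define the bar, ruler and gate patterns from $[a_0]_\varepsilon$, $[b(t)]_\varepsilon$ and $[a(x)]_\varepsilon$, letting $t$ and $x$ range over their intervals. We require the first vertex of each parametrized chord to have height exactly $t$ or $x_j$. The displacements of all other coordinates from the model arc are part of $\mathcal F$. Changing a parameter thus translates one chord vertically, and different parameters involve different letters. This gives (a). Stability and (2) give (c).

For small $\varepsilon$, as the parameters vary, a gate and a ruler can meet only where one of the $d$ chords crosses the top chord of the ruler. Chord $j$ passes below exactly when $x_j<t+\xi_j$, where $\xi_j$ is small and $\mathcal F$-measurable. If $k$ chords pass below, they are the first $k$, and we can move $t$ to $3k+2$ without creating an intersection. Stability and (2) now give (b).

For (d), call a vertical rectangle $Q=e\times[0,t]$ a *frame* if it lies in $\Omega$ (polygons), or if $e$ is a chord of the unit circle and $t<M$ (grids). Almost every strand crosses some frame exactly once, transversally, and misses its boundary. For polygons, take a small rectangle across the first edge, near its foot. For grids, let $e$ cut off the first point of the strand from all its other points. The arc $a_0$ also has this property, and the property is open in both the arc and the frame.

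Choose a compact set $\mathcal K$ of such arcs, containing $a_0$, so large that an upper strand outside $\mathcal K$ begins at a given letter with probability at most $\eta/2$. Its members are the caught strands. By compactness, $\mathcal K$ is a finite union of compact sets $\mathcal K_i$, each served by a single frame $Q_i$. We may give the frames distinct heights.

There is a model arc $a_*$ that misses every $\partial Q_i$ and crosses every $Q_i$ an odd number of times. Start with a generic arc having more letters than a gate, and correct each wrong parity by a thin finger around the top edge of $Q_i$. For grids, the finger is a pair of nearly equal chords crossing $e_i$, just below and just above the top of $Q_i$. It changes no other parity.

Choose a lasso $b_i$ with frame $Q_i$ whose base has height less than $1/10$ and is so close to $e_i$ that it misses $a_*$ and all arcs of $\mathcal K_i$. For small $\varepsilon'<\varepsilon$, let $\mathcal T$ consist of the ruler and bar patterns, $[a_0]_{\varepsilon'}$, $[a_*]_{\varepsilon'}$ and all $[b_i]_{\varepsilon'}$.

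By Lemma 2 and stability, strands in $\mathcal K_i$ are hooked to those in $[b_i]_{\varepsilon'}$. Also $[a_*]_{\varepsilon'}$ is adjacent to every $[b_i]_{\varepsilon'}$, and $[a_0]_{\varepsilon'}$ is adjacent to one of these and to the ruler pattern. So $\mathcal T$ is connected. ∎

The gate, ruler and bar patterns do not depend on $\eta$. This matters for the order in which constants are chosen in §7.

## 5. Most gates can be told apart

Let $U$ be a set of rulers. The *$U$-signature* of a path $a$ in $B_\pm-U$, with ends on $S$, is the vector $(\chi_b(a))_b$, indexed by the rulers $b\in U$ on its side. A gate is *$U$-ambiguous* if another strand on its side, not in $U$, has the same signature. Ambiguity persists when $U$ shrinks.

**Lemma 5.** Fix $\rho>0$, and let $\delta>0$ be sufficiently small. Condition on $\mathcal F$, and fix a set $\mathcal R$ of rulers with at least $\rho n$ on each side. Then w.o.p., uniformly in these data, the following holds for every $U$ obtained from $\mathcal R$ by deleting at most $\delta n$ rulers on each side:

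* every gate is hooked to a member of $U$;
* at most $\delta n/50$ gates are $U$-ambiguous.

*Proof.* Work on one side. By Proposition 4(b), a ruler with $t\in(4.5,5.5)$ is hooked to every gate. W.o.p. there are at least $\rho n/(2\Lambda)>\delta n$ such rulers in $\mathcal R$. This proves the first claim.

Divide each $J_j$ into $q=\lceil\sqrt n\rceil$ equal cells. For a gate $a$ and an index $j$, say that a ruler $b$ *marks* the cell of $J_j$ containing its threshold $t_b+\xi_j(a,b)$, if there is one. The intervals $J_i$ are at distance at least $2$ from each other, so in this case
$$\chi_b(a)\equiv j-1+\mathbf 1\{x_j<t_b+\xi_j(a,b)\}\pmod 2 .\tag{3}$$

Put $\lambda=4\Lambda\delta/\rho$. Fix $a$, $j$ and a union of cells of total length at least $\lambda$. The number of rulers in $\mathcal R$ marking these cells is a sum of independent indicators with mean at least $4\delta n$. By Chernoff's bound it exceeds $\delta n$, except with probability $e^{-\delta n/2}$. There are at most $nd\,2^q=e^{o(n)}$ choices. So w.o.p., for all $a$, $j$ and $U$, the cells not marked by $U$ have total length less than $\lambda$.

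Fix all ruler parameters so that this holds, and fix $U$. For a given gate, call a cell *resolved* if it has two neighbouring cells and both are marked by $U$. The unresolved cells of $J_j$ have total length at most $2\lambda+2/q\le3\lambda$. Call the gate *blurred* if fewer than four of its parameters lie in resolved cells. For small $\delta$,
$$\Pr(\text{blurred})\le2^d(3\Lambda\lambda)^{d-3}\le\delta^{d-4}.$$

If $x_j$ lies in a resolved cell, then by (3) every parameter vector with the same signature has its $j$th coordinate in that cell or a neighbouring one. So the probability that the gate is not blurred and has a prescribed signature is at most $(3\Lambda/q)^4=O(n^{-2})$.

Reveal the gates one at a time. Call a gate a *repeat* if its signature equals that of an earlier gate or of a non-gate strand outside $U$. There are at most $n$ strands. So, given the past, a gate is a repeat with probability at most $\delta^{d-4}+O(1/n)\le2\delta^{d-4}$. With $k=\lceil\delta n/200\rceil$, the probability of at least $k$ repeats is at most
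$$\binom nk(2\delta^{d-4})^k\le(400e\,\delta^{495})^{\delta n/200}.$$

There are at most $(e/\delta)^{\delta n}$ choices of $U$ on this side. Since $495/200>1$, the union bound is exponentially small for small $\delta$. The number of ambiguous gates is at most twice the number of repeats, hence at most $\delta n/100$ on each side. ∎

## 6. Compressing the sphere

Fix $\alpha>0$ such that a gate begins at any given letter with probability at least $2\alpha$, and a gate has at most $1/(4\alpha)$ letters. Let $0<\eta\le\alpha/100$, and apply Proposition 4(d).

Call a strand *weak* if it is not caught, not a gate, and not in a pattern of $\mathcal T$. Weakness is $\mathcal F$-measurable. Whether an uncaught strand begins at a given letter depends on boundedly many nearby letters. So, by the bounded differences inequality, w.o.p. there are at most $2\eta n$ weak strands.

Fix a sequence of patterns on alternating sides that lists every member of $\mathcal T$ on both sides. Pad it with bars if necessary, so that it has exactly one ruler on each side. A *kit* is an interval of strands following this sequence. For an interval $I$, let $G(I)$ and $X(I)$ be its numbers of gates and of weak strands.

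**Lemma 6.** There is $\rho_1>0$ such that w.o.p. there is an $\mathcal F$-measurable family of at least $\rho_1n$ disjoint kits with the following property. If an interval $I$ contains a weak strand and meets $j\ge1$ of these kits, then $G(I)-3X(I)\ge j$.

*Proof.* Divide the word into $N=\lfloor n/L\rfloor$ windows of $L$ letters. A strand is *interior* to a window if its run lies in the window and avoids the first and last letters.

Call a window *good* if it has at least $\alpha L$ interior gates and at most $2\eta L-2$ interior weak strands, and *bad* otherwise. Any leftover letters form one more bad window. At most $2\eta L$ weak strands begin in a good window. The $N$ full windows are independent.

Put $\theta=\alpha/100$. By the law of large numbers, we can fix a large $L$ for which a full window is bad with probability at most $\theta/10$. Then w.o.p. at most $\theta N/4$ windows are bad.

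Call a window *safe* if, in every cyclic interval of windows containing it, the proportion of bad windows is at most $\theta$. Safe windows are good. The unsafe windows are covered by intervals with bad proportion above $\theta$, and a minimal such cover has multiplicity at most two. Hence at most $N/2$ windows are unsafe.

Call a window *perfect* if its interior strands are exactly $\lceil\alpha L\rceil$ gates, then a kit, then $\lceil\alpha L\rceil$ gates. For large $L$ this has positive probability and implies that the window is good. Given which windows are good, the good windows are perfect independently, with a fixed positive probability. So w.o.p. at least $\rho_1n$ windows are both safe and perfect, for some $\rho_1>0$. Take their kits.

Let $I$ be as in the statement, and consider the interval of windows spanned by the first letters of its strands. Let $f$ count the good windows in which at least $\alpha L$ gates of $I$ begin. Since $I$ contains a weak strand, it contains a whole flank of gates beside each chosen kit that it meets. So $f\ge j$.

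The interval of windows has at most $f+2\le3f$ good windows. It contains a safe window, so it has at most $6\theta f$ bad ones. Therefore, for large $L$,
$$G(I)-3X(I)\ge fL(\alpha-18\eta-18\theta)\ge f\alpha L/2\ge j.\qquad∎$$

We now move the sphere while keeping $K_n$ fixed. The strands of $S$ are called *original*. Each later sphere meets $K_n$ in a subset of $K_n\cap S$, so each of its strands is an interval of original strands. Such a strand is *intact* if it is a single original strand, and *merged* otherwise.

**Proposition 7.** W.o.p. there is an incompressible sphere $\Sigma$ of this kind, bounding balls $B'_\pm$, with maps $\varphi:(B'_\pm,\Sigma)\to(B_\pm,S)$ such that:

**(a)** for each intact strand $b$, the map on its side fixes $b$ and satisfies $\varphi^{-1}(b)=b$;

**(b)** every merged strand contains a weak original strand, and there are at most $2\eta n$ merged strands;

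**(c)** the merged strands contain at most $7\eta n$ gates in total.

By (a), homotopies avoiding $b$ map to homotopies avoiding $b$. In particular, intact strands that were hooked remain hooked.

*Proof.* Take the kits of Lemma 6, and apply Lemma 5 to their rulers with a small $\delta_1\le\min(\eta,\rho_1/2)$. Start with $\Sigma=S$ and identity maps. Call a kit intact if all its strands are intact, and let $U$ be the set of rulers of the intact kits. We compress repeatedly, maintaining (a) and the condition that at most $\delta_1n$ kits are not intact.

**One compression.** If the current sphere is compressible, one of its balls contains a proper disk $\Delta$ that misses $K_n$ and has strands on both sides. In this ball, the strands of the intact kits have connected hooking graph, because $\mathcal T$ is connected. By (F1) they lie on one side of $\Delta$. Let $Y$ be the ball on the other side.

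Every intact strand in $Y$ is weak. Indeed, a caught strand or a strand in a pattern of $\mathcal T$ is hooked to a strand of an intact kit by Proposition 4(d), and so is a gate by Lemma 5.

Transfer $Y$ to the opposite ball. This replaces the disk $E=Y\cap\Sigma$ by $\Delta$ and reduces $|K_n\cap\Sigma|$. Map the diminished ball onto the old one by a homeomorphism supported near $\Delta$, away from $K_n$. Map the enlarged ball onto the old one by retracting $Y$ to $E$. Composing with the previous maps gives the new maps $\varphi$. Strands that remain intact miss $E$, so (a) is preserved.

**An invariant.** Call an original strand *dead* once it has lain in a transferred ball, and *live* until then. For a current strand $\tau$, by induction,
$$\varphi(\tau)=a_1\beta_1a_2\cdots\beta_{\ell-1}a_\ell,$$
where the $a_i$ are its live original strands and the $\beta_i$ are paths in $S$. It is intact exactly when $\ell=1$. Let $g$ be its number of dead gates that are not $U$-ambiguous, and $w$ its number of dead weak strands. We claim that
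$$g+3(\ell-1)\le3w.\tag{4}$$

This holds initially, and shrinking $U$ cannot increase $g$. Consider one compression, keeping $U$ at its value before that compression. Let $\tau$ be a strand in $Y$, and let $g',w'$ be its counts after its live strands die. Then $g'+3\le3w'$, as follows.

* If $\ell=1$, then $\tau$ is weak, so $g'=0$ and $w'=1$.
* If $\ell=2$, then $\varphi(\tau)$ has zero $U$-signature, by (F1) and (a). By (F2), $a_1$ and $a_2$ have equal signatures. Neither is in $U$, so any gate among them is ambiguous. Thus $g'=g$, and (4) applies.
* If $\ell\ge3$, then $g'+3\le g+\ell+3\le g+3(\ell-1)\le3w$.

A newly formed strand consists of $k+1$ old strands of the opposite ball, joined by $k$ strands from $Y$. Adding (4) for the former to $g'+3\le3w'$ for the latter gives (4) for the new strand.

**Few kits are lost.** After the compression, let $\tau$ be any merged strand, so that $\ell\ge2$. By (4) it contains a weak strand, and it contains at most $g+\ell\le3w$ gates that are not $U$-ambiguous. Hence
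$$G(\tau)-3X(\tau)\le\#\{U\text{-ambiguous gates in }\tau\}.\tag{5}$$
Sum (5) over the merged strands that meet kits. By Lemmas 6 and 5, at most $\delta_1n/50$ kits in total are now not intact. So the induction continues.

The process ends because $|K_n\cap\Sigma|$ decreases, and the final sphere is incompressible. We have shown (a) and (b). Summing (5) over all merged strands bounds their number of gates by $6\eta n+\delta_1n/50\le7\eta n$, which is (c). ∎

## 7. Proof of Theorem 1

**Trunk.** Consider intervals of six original strands of the form

> gate, ruler, ruler, bar, bar, gate.

The core of such an interval has one ruler and one bar on each side. Such an interval occurs with positive probability inside a window of fixed length. Hence, for some $\rho>0$, w.o.p. there is an $\mathcal F$-measurable family of at least $\rho n$ disjoint ones. Apply Lemma 5 to their rulers, with a small $\delta\le\rho/10$.

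Neither $\rho$ nor $\delta$ depends on $\eta$. Now put $\eta=\min(\alpha,\delta)/100$, and take the sphere $\Sigma$ of Proposition 7.

Our intervals contain no weak strands. So a merged strand that contains part of one of them must contain one of its two gates. Thus all but at most $7\eta n$ of the intervals consist of intact strands. Take these as the blocks of Proposition 3, and put $s=\delta n/2$. Their number is $m\ge9\delta n>3s+1$.

Let $|V|\le s$, and let $U$ be the set of rulers of the blocks outside $V$. At most $s+7\eta n\le\delta n$ rulers have been deleted on each side, so Lemma 5 applies to $U$.

Every bar is hooked to every ruler, and every gate is hooked to a member of $U$. These relations persist for $\Sigma$, which proves (H1).

Suppose an end strand $a$ is $V$-parallel to a strand $a'$ of $\Sigma$. Applying $\varphi$ shows that $a$ and $\varphi(a')$ have the same $U$-signature. If $a'$ is intact, then $a$ is $U$-ambiguous. Each merged strand $a'$ accounts for at most one gate that is not ambiguous, since two such gates would share a signature. The number of $V$-parallel end strands is therefore at most
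$$\delta n/50+2\eta n\le s/5 .$$
This proves (H2). Proposition 3 gives, w.o.p.,
$$\operatorname{trunk}(K_n)>\delta n/40 .$$

**Bridge number.** This follows from $\operatorname{trunk}\le2\operatorname{bridge}$.

**Crossing number.** It suffices to show that every knot satisfies
$$\operatorname{trunk}(K)\le62\sqrt{\operatorname{cr}(K)}+4.\tag{6}$$
This is clear for the unknot. Otherwise take a minimal diagram. It is a loopless 4-regular planar graph with $N=\operatorname{cr}(K)$ vertices.

By the Lipton–Tarjan theorem [LT], the vertices of an $N$-vertex planar graph can be partitioned into $X_1,X_0,X_2$, with no edge from $X_1$ to $X_2$, with $|X_1|,|X_2|\le2N/3$ and $|X_0|\le\sqrt{8N}$. List the vertices in the order $X_1,X_0,X_2$, ordering $X_1$ and $X_2$ recursively. The number of edges leaving any initial segment of the list is at most
$$4\sqrt{8N}\sum_{i\ge0}(2/3)^{i/2}<62\sqrt N .$$

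Lift the two branches at the $i$th crossing to heights $i\pm\frac14$, according to which is over, and lift each edge monotonically. The result represents $K$. A regular horizontal plane within $\frac12$ of height $i$ can meet only the four edges at crossing $i$ and the edges joining an earlier crossing to a later one. It meets each at most once. This proves (6), and Theorem 1 follows. ∎

**Remark.** In the polygon model, the exponential rate in the crossing number statement is optimal up to the constant. Split the vertices into $k$ consecutive groups of nearly equal size, and confine the groups to $k$ small balls with disjoint projections. This has probability at least $e^{-C_kn}$, and gives a diagram with at most $n^2/k+O(kn)$ crossings. Hence $\Pr(\operatorname{cr}(K_n)\le\varepsilon n^2)\ge e^{-C(\varepsilon)n}$ for every $\varepsilon>0$ and all large $n$. The theorem does not decide whether the probability of a single knot type decays faster than exponentially.
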